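\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fC}{\mathfrak C}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\MP}{(\mathrm{MP})}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{The critical branching rate of mutually catalytic branching in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
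\maketitle

\begin{abstract}
In \cite{DEFMPX02a}, mutually catalytic branching in $\R^2$ was constructed under the assumption that the branching rate $\gamma$ is small.

We show that this assumption can be relaxed but not removed, and we find the threshold. For motion generator $\frac12\Delta$, the martingale problem, with the collision local time defined as an $L^1$-limit, has a solution if and only if $\gamma\le 8$. In this range, solutions arise as limit points of the rescaled lattice model.

The proof identifies the peaks that carry the quadratic variation: at spatial scale $\sqrt\delta$, their height is $\delta^{-\gamma/16+o(1)}$.
\end{abstract}

\noindent\textbf{2020 Mathematics Subject Classification.} Primary 60J68; Secondary 60H15, 60G44, 60G57, 60K35.

\medskip\noindent\textbf{Keywords:} mutually catalytic branching, collision local time, martingale problem, self-duality, phase transition.

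\section{Introduction and main results}

In this paper, we determine the branching rates for which mutually catalytic branching exists in the plane. The model describes two diffusing populations, each branching at a rate proportional to the density of the other. Formally,
\begin{equation}\label{eq:MCB}\tag{MCB}
\partial_tu=\tfrac12\Delta u+\sqrt{\gamma uv}\,\dot W^1,\qquad
\partial_tv=\tfrac12\Delta v+\sqrt{\gamma uv}\,\dot W^2,
\end{equation}
where $\dot W^1,\dot W^2$ are independent space-time white noises and $\gamma>0$.

Dawson and Perkins \cite{DP98} constructed solutions on $\R$ and on $\Z^d$, and Mytnik \cite{Myt98} obtained uniqueness from a self-duality. On $\R^2$ the equation is critical, because diffusive scaling leaves $\gamma$ unchanged. Dawson, Etheridge, Fleischmann, Mytnik, Perkins and Xiong \cite{DEFMPX02a,DEFMPX02b} interpreted $uv$ as a collision local time and constructed a solution when $\gamma$ is below an explicit constant smaller than $1$. Uniqueness for small $\gamma$ was proved in \cite{DFMPX03}. The restriction on $\gamma$ comes from fourth moment estimates. To our knowledge, it has remained open whether it is needed, and neither existence nor non-existence was known for larger rates.

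A related construction appears in Nakashima's work \cite{Nak25} on the critical $2d$ stochastic heat flow. There, the quadratic variation of a lattice model is passed to the limit and identified as a limit of mollified squares. It is then used to locate the high peaks of the limiting measure. We pass to the limit in a similar way for \eqref{eq:MCB}, where the heights of the peaks can be computed exactly. This computation replaces the fourth moments used in \cite{DEFMPX02a,Nak25}, and it decides the existence question in both directions.

\subsection{The martingale problem}

Let $M_F(\R^2)$ be the space of finite measures with the weak topology. Let $p_t$ and $P_t$ be the kernel and the semigroup of $\frac12\Delta$. We fix non-zero $\phi_1,\phi_2\in C_c^+(\R^2)$.

\begin{definition}\label{def:MP}
A continuous adapted $M_F(\R^2)^2$-valued process $X=(X^1,X^2)$ with $X_0^i=\phi_i\,\dd x$ solves $\MP_\gamma$ if there is a continuous, increasing, adapted $M_F(\R^2)$-valued process $L$, with $L_0=0$, such that the following hold.
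\begin{enumerate}[label=(\roman*)]
\item For $\psi\in C_b^2(\R^2)$, the processes
$M_t^i(\psi)=X_t^i(\psi)-X_0^i(\psi)-\int_0^tX_s^i(\tfrac12\Delta\psi)\dd s$
are continuous $L^2$-martingales, and $\la M^i(\psi),M^j(\psi')\ra_t=\gamma\one_{\{i=j\}}L_t(\psi\psi')$.
\item For $\psi\in C_b(\R^2)$ and $t\ge0$,
\[
L_t(\psi)=\lim_{\delta\to0}\frac1\delta\int_0^\delta\dd r\int_0^t\dd s\int_{\R^2}P_rX_s^1(y)\,P_rX_s^2(y)\,\psi(y)\,\dd y\quad\text{in }L^1(\PP).
\]
\end{enumerate}
\end{definition}

We write $\overline X=X^1+X^2$ and view $L$ as a measure $L(\dd s,\dd y)$. Let $(u_t,v_t)$ be the model on $\Z^2$ (see Section \ref{sec:setting}) started from $(\phi_1(\cdot/\sqrt N),\phi_2(\cdot/\sqrt N))$, and set
\[
X_t^N=\frac1N\sum_{x\in\Z^2}\big(u_{Nt}(x),v_{Nt}(x)\big)\,\delta_{x/\sqrt N}.
\]

\begin{theorem}\label{thm:main}
\begin{enumerate}[label=(\arabic*)]
\item If $0<\gamma\le8$, then $\{X^N\}_{N\ge1}$ is tight in $C(\R_+,M_F(\R^2)^2)$, and every limit point solves $\MP_\gamma$. If $\gamma<8$, then $t\mapsto L_t(1)$ is a.s.\ absolutely continuous for every limit point.
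\item If $\gamma>8$, then $\MP_\gamma$ has no solution.
\end{enumerate}
\end{theorem}

By a time change, the threshold for the generator $\frac{\sigma^2}2\Delta$ is $8\sigma^2$.

\begin{remark}
In \cite{DEFMPX02a}, the limit in (ii) is only required to hold in probability, although the solution constructed there satisfies (ii) as stated. Convergence in $L^1$ amounts to $L$ having the mean predicted by the heat flow (Lemma \ref{lem:mean}). Part (2) concerns all solutions with this property, and it assumes no higher moments. We do not treat possible solutions whose collision local time has a smaller mean. We also do not address uniqueness in law in the new range of rates.
\end{remark}

\subsection{The peaks that carry the quadratic variation}

In \cite{Nak25}, the quadratic variation of the stochastic heat flow is shown to force peaks of logarithmic height. For \eqref{eq:MCB}, the height is a power.

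\begin{theorem}\label{thm:peaks}
Let $0<\gamma\le8$ and let $X$ be a limit point of $\{X^N\}$. For all $T,\e>0$,
\[
\lim_{\delta\to0}\E\int_\delta^T\!\!\int_{\R^2}\one\left\{\left|\frac{\log P_\delta\overline X_{s-\delta}(y)}{\log(1/\delta)}-\frac\gamma{16}\right|>\e\right\}L(\dd s,\dd y)=0.
\]
\end{theorem}

\begin{remark}
Here is a heuristic explanation of the threshold. The self-duality pairs two independent systems, with rates $\gamma$ and $\tilde\gamma$, at a point where both have a collision. A ball of radius $\sqrt\delta$ around that point contributes about $\delta^{1-(\gamma+\tilde\gamma)/16}$ to the pairing. If $\gamma+\tilde\gamma<16$, small scales are negligible, and we can raise the rate by a Gronwall argument in $\gamma$. If $\gamma+\tilde\gamma>16$, the pairing diverges. The two systems are then exactly dual even when $\gamma\ne\tilde\gamma$, which is incompatible with their variances.
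\end{remark}

\begin{remark}
Several tools are borrowed. Planar Brownian motion in a quadrant was used for this model in \cite{DP98,BDE11}. The pairing is Mytnik's \cite{Myt98}, and duality with an error term is classical \cite[Section 4.4]{EK86}. Size-biasing and second moments truncated at a barrier are familiar from branching processes and multiplicative chaos \cite{LPP95,Ber17}.
\end{remark}

\subsection{Organization of the paper}

Section \ref{sec:prelim} collects preliminaries and states the main estimate, Proposition \ref{pro:key}. Section \ref{sec:exist} proves Theorem \ref{thm:main}(1) and Theorem \ref{thm:peaks}. Section \ref{sec:nonexist} proves Theorem \ref{thm:main}(2). The appendices prove the lattice estimates, without using Sections \ref{sec:exist} and \ref{sec:nonexist}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Setting and known results}\label{sec:setting}

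On $\Z^2$, let $\Delta f(x)=\sum_{y\sim x}(f(y)-f(x))$, and let $q_t$ and $Q_t$ be the kernel and the semigroup of $\frac12\Delta$. We use the local limit theorem and the standard bounds
\begin{equation}\label{eq:q}
\begin{gathered}
q_t(x)\le\frac C{1+t+|x|^2},\qquad \|q_t-q_s\|_1\le C\,\frac{t-s}s\quad(0<s\le t),\\
q_t(0)=\frac1{2\pi t}+O(t^{-2}),\qquad q_t(x)\ge\frac1{Ct}e^{-C|x|^2/t}\quad(t\ge1).
\end{gathered}
\end{equation}

A \emph{system} with rate $\gamma\ge0$ is a non-negative weak solution of \eqref{eq:MCB} on $\Z^2$, driven by independent Brownian motions. Its initial state may be random, with total mass having all moments. Systems exist and are unique in law \cite[Section 2]{DP98}. Moreover, for bounded $\psi$, the processes $s\mapsto\la u_s,Q_{t-s}\psi\ra$ and $s\mapsto\la v_s,Q_{t-s}\psi\ra$ are orthogonal continuous martingales, each with bracket $\gamma\int_0^s\la u_rv_r,(Q_{t-r}\psi)^2\ra\dd r$.

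Put $m=u+v$. Since $\la u,v\ra\le\|m\|_1^2$, the Burkholder--Davis--Gundy (BDG) and Gronwall inequalities show that $\sup_{s\le t}\|m_s\|_1$ has all moments. Orthogonality gives
\[
c_t(x):=\sum_y\E[u_t(y)v_t(y+x)]=(q_{2t}*c_0)(x).
\]
We set $\fc=\sup_xc_0(x)$, so that $c_t\le\fc$. A constant multiple of a system is a system with the same rate, which allows us to normalize $\fc$.

For two pairs of non-negative functions, define
\[
w\big((u,v),(\tilde u,\tilde v)\big)=\tfrac12\la u+v,\tilde u+\tilde v\ra+\tfrac{\mathrm i}2\la u-v,\tilde u-\tilde v\ra .
\]
We use the same definition for a pair of measures and a pair of functions on $\R^2$. The pairing $w$ lies in the sector $\Sigma=\{|\arg w|\le\pi/4\}\cup\{0\}$, and $|w|\le\la m,\tilde m\ra$.

\begin{lemma}\label{lem:dual}
Let $f$ be holomorphic near $\Sigma$, with $f''$ bounded on $\Sigma$. Fix a deterministic initial state, and let $\E_\gamma$ refer to the system $(u,v)$ with rate $\gamma$ started there. Let $(\tilde u,\tilde v)$ be an independent system with rate $\tilde\gamma$, started from $(\psi,\psi)$ with $0\le\psi\in\ell^1$. Then
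\[
\E_\gamma f(\la m_t,\psi\ra)-\E_{\tilde\gamma}f(\la m_t,\psi\ra)=(\gamma-\tilde\gamma)\int_0^t\E\big[f''(w_s)\la u_sv_s,\tilde u_{t-s}\tilde v_{t-s}\ra\big]\dd s,
\]
where $w_s=w((u_s,v_s),(\tilde u_{t-s},\tilde v_{t-s}))$.
\end{lemma}

\begin{proof}
With $(\tilde u,\tilde v)$ frozen, the complex bracket of $w$ has density $2\gamma\la uv,\tilde u\tilde v\ra$. With $(u,v)$ frozen, it has density $2\tilde\gamma\la uv,\tilde u\tilde v\ra$. Apply It\^o's formula in each time variable. The Laplacian terms cancel by symmetry, so $\E f(w_t)-\E f(w_0)$ equals the right-hand side. Taking equal rates in this identity shows that $\E f(w_0)=\E_{\tilde\gamma}f(\la m_t,\psi\ra)$.
\end{proof}

\subsection{Conformal martingales in the quadrant}

A \emph{conformal pair} consists of two orthogonal, non-negative, continuous $L^2$-martingales with equal brackets. The following lemma is the source of the constant $16$.

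\begin{lemma}\label{lem:conf}
Let $(U_s,V_s)_{s\le T}$ be a conformal pair with deterministic $U_0,V_0>0$. Put $S=U+V$, $Y=\log(S_T/S_0)$ and $\widehat\PP=\frac{U_TV_T}{U_0V_0}\PP$. The following hold, with universal implicit constants.
\begin{enumerate}[label=(\arabic*)]
\item $\widehat\E[e^{-Y}]\le2$, and $\widehat\PP(\sup_sS_s\ge\theta)\le2\widehat\PP(S_T\ge\theta/4)$ for $\theta>0$.
\item For $0<\eta\le\frac12$ and $\kappa_\eta=2^{-1-\eta/2}\sin\frac{\pi\eta}4=\frac{\pi\eta}8(1+O(\eta))$,
\[
\widehat\E[e^{-\eta Y}]=1-\kappa_\eta\frac{S_0^\eta\big(\E[S_T^{2-\eta}]-S_0^{2-\eta}\big)}{U_0V_0}+O(\eta).
\]
\item $\displaystyle\widehat\E[Y]=\frac\pi4\frac{\E\la U\ra_T}{U_0V_0}+O(1)$.
\item Let $R=(R^1,R^2)$ be another conformal pair such that $\la U,R^1\ra$ and $\la V,R^2\ra$ are non-decreasing and $\la U,R^2\ra=\la V,R^1\ra=0$. For $e\in[0,\infty)^2$, the process $\log|R+e|$, stopped so as to remain bounded, is a $\widehat\PP$-submartingale.
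\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $\E[U_TV_T/S_T]\le\E[U_T\wedge V_T]\le U_0\wedge V_0\le2U_0V_0/S_0$. For the second claim, apply this bound and Markov's inequality conditionally at the first time $S\ge\theta$.

(2) Let $D=U-V$ and $h_\eta(x)=\re(1+\mathrm ix)^{2-\eta}$. Then $\re(S+\mathrm iD)^{2-\eta}=S^{2-\eta}h_\eta(D/S)$ is a martingale. The function $h_\eta(x)$ is smooth in $(\eta,x)$, with $h_0(x)=1-x^2$ and $h_\eta(\pm1)=4\kappa_\eta$. Hence $h_\eta(x)=4\kappa_\eta+(1-x^2)(1+O(\eta))$ on $[-1,1]$. One quarter of the martingale is therefore
\[
\kappa_\eta S^{2-\eta}+UVS^{-\eta}(1+O(\eta)).
\]
Take expectations and use (1) for the error term.

(3) Subtract $1$ in (2), divide by $\eta$ and let $\eta\to0$, using $\la S\ra=2\la U\ra$.

(4) The function $g=\log|\cdot+e|$ is harmonic and non-decreasing in each coordinate on the quadrant. So the drift of $UVg(R)$ is $V\partial_1g\,\dd\la U,R^1\ra+U\partial_2g\,\dd\la V,R^2\ra\ge0$.
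\end{proof}

We also use this lemma conditionally on the past. If $U_0V_0=0$, then $UV$ vanishes identically and the pair contributes nothing.

\subsection{The system seen from a collision}

Consider a system, a target time $t$ and a site $z$. For $s\le t$, set
\[
U_s=Q_{t-s}u_s(z),\qquad V_s=Q_{t-s}v_s(z),\qquad S_s=U_s+V_s .
\]
Then $(U,V)$ is a conformal pair. Define a measure on $\Omega\times\Z^2$ by
\[
\Q_t[F]=\sum_z\E[u_t(z)v_t(z)F(\cdot,z)].
\]
Its mass is $c_t(0)\le\fc$. If $F$ is $\F_s$-measurable, then $\Q_t[F]=\sum_z\E[U_sV_sF]$. For a lag $\delta\in[0,t]$, put
\[
a=\frac\gamma{16},\qquad Y_\delta=\log\frac{S_{t-\delta}}{S_0},\qquad j=\log\frac{1+t}{1+\delta}.
\]
Given $b\in(0,\frac12)$ and $\Lambda\ge1$, define the time at which $S$ crosses a barrier:
\[
\sigma_\Lambda=\inf\Big\{s\le t:S_s>e^\Lambda\Big(\frac{1+t}{1+t-s}\Big)^bS_0\Big\}\wedge t .
\]

\begin{proposition}\label{pro:key}
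\begin{enumerate}[label=(\arabic*)]
\item Let $\bar\gamma<8$ and $b\in(\bar\gamma/16,1/2)$. There is $C=C(\bar\gamma,b)$ such that every system with rate at most $\bar\gamma$ satisfies
\[
\Q_t(\sigma_\Lambda<t)\le C\fc\,\Lambda^{-1/2}\qquad(t\ge0,\ \Lambda\ge1).
\]
\item Let $\gamma\le8$ and $\e>0$. Then $\Q_t(|Y_\delta-aj|>\e J)\le\fc\cdot o(1)$ as $J\to\infty$, uniformly over systems with rate $\gamma$ and over $\delta\le t$ with $j\le J$.
\end{enumerate}
\end{proposition}

The next lemma says that a peak is also high at points near the collision.

\begin{lemma}\label{lem:lower}
Let $\gamma<8$ and $\e>0$. Suppose $\delta\ge1$, $x\in\Z^2$, $\rho:=\delta\vee|x|^2\le t$ and $t'\in\{t,t+\delta\}$. Put $J=\log\frac{1+t}{1+\rho}$. Then, uniformly in these parameters and over systems with rate $\gamma$,
\[
\Q_t\big(Q_\delta m_{t'-\delta}(z+x)<e^{(a-\e)J}S_0\big)\le\fc\cdot o(1)\qquad(J\to\infty).
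\]
\end{lemma}

These results are proved in Appendices \ref{app:key} and \ref{app:lower}.

\subsection{The mean of the collision local time}

Under (i), each $M^i$ extends to an orthogonal martingale measure in the sense of Walsh \cite{Wal86}. As in \cite[Section II.5]{Per02}, it follows that $r\mapsto(P_{s-r}X^1_r(y),P_{s-r}X^2_r(y))$ is a conformal pair on compact subintervals of $[0,s)$. Its bracket is $\gamma\iint p_{s-r}(z-y)^2L(\dd r,\dd z)$.

\begin{lemma}\label{lem:mean}
Assume (i) of Definition \ref{def:MP}. Then (ii) holds if and only if, for all $r<t$ and $\psi\in C_b(\R^2)$,
\begin{equation}\label{eq:mean}
\E[L_t(\psi)-L_r(\psi)\mid\F_r]=\int_r^t\!\!\int P_{s-r}X_r^1(y)\,P_{s-r}X_r^2(y)\,\psi(y)\,\dd y\,\dd s .
\end{equation}
\end{lemma}

\begin{proof}
Assume (ii). The product of a conformal pair is a martingale. Conditioning the approximations in (ii) on $\F_r$ therefore gives the analogue of \eqref{eq:mean} for the interval $[r',t]$, $r'>r$. Let $r'\downarrow r$.

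The converse is Meyer's approximation by Laplacians \cite[Chapter VII]{DM82}, whose proof we recall. Let $\psi\ge0$ and $A=L(\psi)$. By \eqref{eq:mean}, the approximation in (ii) equals $\delta^{-1}\int_0^t\E[A_{s+\delta}-A_s\mid\F_s]\dd s$. This is an average of discrete compensators of $A$ along grids of mesh $\delta$. If $A$ is bounded, each compensator differs from the sum of the increments $\Delta A$ by a variable with second moment at most $\E\sum(\Delta A)^2$. This tends to zero by continuity. In general, replacing $A$ by $A\wedge K$ costs at most $2\E(A_{t+1}-K)^+$ in $L^1$.
\end{proof}

\section{Proofs of Theorem \ref{thm:main}(1) and Theorem \ref{thm:peaks}}\label{sec:exist}

Put $Z^N_t=\overline X{}^N_t(1)$ and
\[
L_t^N=\int_0^t\frac1N\sum_xu_{Ns}(x)v_{Ns}(x)\,\delta_{x/\sqrt N}\,\dd s .
\]
Then $X^N$ satisfies (i) with the rescaled lattice Laplacian and with $L^N$. In particular, $\la Z^N\ra=2\gamma L^N(1)$. The underlying system has $\fc\le CN$, $\|m_0\|_1\le CN$ and $S_0\le C$.

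\subsection{A truncated second moment}

\begin{lemma}\label{lem:trunc}
Consider a system with rate $\gamma<8$ and $\|m_0\|_1\le M$ a.s. For $t\ge0$, $H>0$ and $\Lambda\ge1$, we have $\la u_t,v_t\ra\le G+B$, where $G,B\ge0$ and
\[
\E G^2\le C\fc\big(HM+H^2e^{2\Lambda}(1+t)\big),\qquad \E B\le\Q_t(S_0>H)+C\fc\,\Lambda^{-1/2}.
\]
\end{lemma}

\begin{proof}
Fix $b\in(\gamma/16,1/2)$. Let $B$ be the sum of $u_t(z)v_t(z)$ over the sites where $S_0>H$ or $\sigma_\Lambda<t$. Proposition \ref{pro:key}(1) bounds $\E B$. Let $G$ be the value at time $t$ of the martingale
\[
G_s=\sum_z\one_{\{S_0\le H\}}U_{s\wedge\sigma_\Lambda}V_{s\wedge\sigma_\Lambda}.
\]
Since $G_0\le HM$ and $\E G_0\le\fc$, we have $\E G_0^2\le HM\fc$. In $\dd G_s$, the martingale part of $\dd u_s(y)$ has the coefficient
\[
\sum_z\one_{\{S_0\le H,\,s<\sigma_\Lambda\}}V_s\,q_{t-s}(z-y)\le He^\Lambda\Big(\frac{1+t}{1+t-s}\Big)^b,
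\]
and similarly for $v$. Hence $\E\la G\ra_t\le2\gamma\fc H^2e^{2\Lambda}\int_0^t(\frac{1+t}{1+r})^{2b}\dd r$. The claim follows because $2b<1$.
\end{proof}

\subsection{Compactness of the quadratic variation}

\begin{lemma}\label{lem:tight}
Let $\gamma\le8$. For each $t$, the families $\{L_t^N(1)\}_N$ and $\{(Z_t^N)^2\}_N$ are uniformly integrable. Moreover, $\{L^N(1)\}_N$ is tight in $C(\R_+)$. If $\gamma<8$, its limit points are absolutely continuous.
\end{lemma}

\begin{proof}
The two uniform integrability statements are equivalent. This follows from de la Vall\'ee Poussin's criterion, Doob's inequality and the BDG inequality for moderate functions \cite[Section IV.4]{RY99}.

\emph{The case $\gamma<8$.} Apply Lemma \ref{lem:trunc} with a constant $H\ge\sup S_0$. It shows that $N^{-1}\la u_{Ns},v_{Ns}\ra$ is uniformly integrable over $N\ge1$ and $s\le T$. So, for some convex superlinear $\Psi$,
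\[
\sup_N\E\int_0^T\Psi\big(\partial_sL_s^N(1)\big)\dd s<\infty .
\]
All assertions follow from this bound.

\emph{Uniform integrability for $\gamma=8$.} Let $\gamma'\in[4,8)$. In Lemma \ref{lem:dual}, let $\psi$ increase to the constant $1/N$. For any initial state at time $Ns$, we obtain
\begin{equation}\label{eq:lip}
\big|\E_8f(Z^N_{s+h})-\E_{\gamma'}f(Z^N_{s+h})\big|\le(8-\gamma')\sup_\Sigma|f''|\;\E_8\big[L^N_{s+h}(1)-L^N_s(1)\big].
\end{equation}
Take $s=0$ and $f(w)=w^2(1-e^{-\lambda w})$, for which $\sup_\Sigma|f''|$ does not depend on $\lambda>0$. The previous case gives
\[
\limsup_{\lambda\to0}\sup_N\E_8f(Z_t^N)\le Ct(8-\gamma').
\]
Letting $\gamma'\uparrow8$ proves the uniform integrability of $(Z_t^N)^2$.

\emph{Tightness for $\gamma=8$.} Fix $K,T$ and $\gamma'$. For $h\in(0,1)$, $N\ge1/h$ and $s\le T$, put
\[
D_s=L^N_{s+h}(1)-L^N_s(1),\qquad A_s=\{Z_s^N\le K\},\qquad\chi(x)=x\wedge x^2 .
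\]
Let $\E'$ refer to the model with rate $8$ until time $Ns$ and rate $\gamma'$ afterwards.

For $r\in[h^{5/4},h]$, apply Lemma \ref{lem:trunc} to the system started from $\one_{A_s}(u_{Ns},v_{Ns})$, with $t=Nr$ and $H=h^{-3/4}$. The event $\{S_0>H\}$ is determined at time $Ns$. Its measure can therefore be bounded using the original system with rate $8$, target time $N(s+r)$ and lag $Nr$. For these parameters, $aj\le\frac58\log\frac1h+C$. By Proposition \ref{pro:key}(2), the measure is $N\cdot o(1)$ as $h\to0$.

We integrate over $r$ and bound the range $r<h^{5/4}$ by its mean. This gives $D_s\one_{A_s}\le G+B$ with
\[
\E'G^2\le Ch^2\big(Kh^{-3/4}+e^{2\Lambda}h^{-1/2}\big),\qquad\E'B\le h\big(o(1)+C\Lambda^{-1/2}\big).
\]
Since $\chi(G+B)\le4G^2+2B$ and $\Lambda$ is arbitrary, $\E'[\chi(D_s);A_s]=o(h)$, uniformly in $s$ and $N$.

Now condition on $\F_{Ns}$ and use \eqref{eq:lip} with
\[
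f(w)=(w-Z_s^N)^2(1-e^{Z^N_s-w})^2 .
\]
On $A_s$, we have $\sup_\Sigma|f''|\le C_K$, and $f(Z_s^N+y)$ is comparable to $\chi(y^2)$ for $y\ge-K$. Also $\chi(y^2)$ is comparable to the square of the convex function $\sqrt{1+y^2}-1$. By the Doob and BDG inequalities, the conditional means of $f(Z^N_{s+h})$ and $\chi(D_s)$ are therefore comparable, at either rate. Hence
\[
\E[\chi(D_s);A_s]\le o(h)+C_K(8-\gamma')h .
\]
Sum over $s\in h\Z\cap[0,T]$, and let $h\to0$ and then $\gamma'\uparrow8$. Since $\PP(\sup_sZ_s^N>K)\le C/K$, we conclude that $\max_sD_s\to0$ in probability as $h\to0$, uniformly in $N\ge1/h$. This proves tightness.
\end{proof}

\subsection{Identification of the limit}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
For $\psi\in C_b^2(\R^2)$, the martingale parts of $X^N(\psi)$ have brackets whose increments are dominated by those of $\gamma\|\psi\|_\infty^2L^N(1)$. The drifts have derivatives bounded by $C_\psi\sup_sZ_s^N$. So Lemma \ref{lem:tight} gives tightness of these real-valued processes.

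Let $\psi_R=\psi_1(\cdot/R)$, where $\psi_1$ is smooth, vanishes on the unit ball and equals $1$ outside the ball of radius $2$. For large $R$,
\[
\E\sup_{t\le T}\overline X{}^N_t(\psi_R)\le CR^{-2}+C\big(\E L_T^N(\psi_R^2)\big)^{1/2}.
\]
The mean of $L^N$ is given by the heat flow, so this tends to zero as $R\to\infty$, uniformly in $N$. The tightness criterion for measure-valued processes \cite[Theorem II.4.1]{Per02} now shows that $(X^N,L^N)$ is tight.

Let $(X,L)$ be a limit point. The squares of the martingales and their brackets are uniformly integrable by Lemma \ref{lem:tight}, so (i) passes to the limit. The lattice analogue of \eqref{eq:mean} holds exactly. We pass to the limit in it on $[r',t]$, $r'>r$, using the local limit theorem and the uniform integrability of $L_t^N(1)$ and $(Z_r^N)^2$. Letting $r'\downarrow r$ gives \eqref{eq:mean}, and Lemma \ref{lem:mean} gives (ii). Absolute continuity for $\gamma<8$ is part of Lemma \ref{lem:tight}.
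\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:peaks}]
The lattice version of the integral in the theorem is taken with respect to $N^{-1}\Q_{Ns}\,\dd s$. For this system,
\begin{equation}\label{eq:smallS}
\Q_t(S_0<\theta)\le\theta\sum_zS_0\le CN\theta .
\end{equation}
For small $\kappa>0$, discard the sets $\{s\le\delta^\kappa\}$ and $\{S_0<\delta^\kappa\}$, which have measure $O(\delta^\kappa)$. On the remainder, apply Proposition \ref{pro:key}(2) with $t=Ns$ and lag $N\delta$. The event in the theorem is open, so the bound passes to the limit by the local limit theorem and Fatou's lemma.
\end{proof}

\section{Proof of Theorem \ref{thm:main}(2)}\label{sec:nonexist}

Suppose that $X$ solves $\MP_\gamma$ with $\gamma>8$. Choose $\tilde\gamma\in(0,8)$ and $\alpha>0$ such that
\[
1-\frac\gamma{16}<\alpha<\frac{\tilde\gamma}{16}.
\]
Let $\Q=L(\dd s,\dd y)\,\dd\PP$, restricted to a bounded time interval. By \eqref{eq:mean} and a monotone class argument,
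\begin{equation}\label{eq:palm}
\Q[F]=\iint\E\big[P_\delta X^1_{s-\delta}(y)\,P_\delta X^2_{s-\delta}(y)\,F(s,y)\big]\dd y\,\dd s
\end{equation}
whenever $F\ge0$ vanishes for $s\le\delta$ and $(s,y)\mapsto F(s+\delta,y)$ is predictable.

\subsection{Peaks of an arbitrary solution}

\begin{lemma}\label{lem:high}
For $\Q$-a.e.\ $(\omega,s,y)$, we have $\limsup_{\e\to0}\e^{-2\alpha}\,\overline X_s(B(y,\e))=\infty$.
\end{lemma}

\begin{proof}
If the upper limit is finite, then $P_\delta\overline X_s(y)=O(\delta^{\alpha-1})$, and $1-\alpha<\gamma/16$. So it suffices to show that, along $\delta=2^{-n}$,
\[
\bar\ell:=\limsup_{\delta\to0}\frac{\log(1+P_\delta\overline X_s(y))}{\log(1/\delta)}\ge\frac\gamma{16}\qquad\Q\text{-a.e.}
\]
Let $T_K=\inf\{r:\overline X_r(1)\ge K\}$ with $K>\overline X_0(1)$. Take $F=\one_H\one_{(t_1,t_2]}(s)g(y)$, where $g\in C_c^+(\R^2)$, $H\in\F_{t_1}$ and $H\subset\{T_K>t_1\}$. For fixed $(s,y)$, consider the conformal pairs
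\[
(U_r,V_r)=P_{s-r}X_r(y),\qquad R_r=P_{\delta+s-r}X_r(y).
\]
Put $S=U+V$, $\sigma=(s-\delta)\wedge T_K$ and $\ell_\delta=\log(1+R^1_{s\wedge T_K}+R^2_{s\wedge T_K})$.

For $s>t_1+\delta$, apply \eqref{eq:palm} and Lemma \ref{lem:conf}(4), with $e=(1,1)$, between the times $\sigma$ and $(s-\delta')\wedge T_K$. Then let $\delta'\to0$ by bounded convergence. Since $R^1_\sigma+R^2_\sigma\ge S_\sigma/2$, this gives
\[
\Q[F\ell_\delta]\ge\int_{t_1+\delta}^{t_2}\!\!\int g(y)\,\E\big[\one_HU_\sigma V_\sigma\log(1+S_\sigma)\big]\dd y\,\dd s-C .
\]
Next, apply Lemma \ref{lem:conf}(3) on $[t_1,\sigma]$, together with $UV\log^-S\le1$ at time $t_1$. We obtain
\[
\Q[F\ell_\delta]\ge\frac{\pi\gamma}4\,\E\Big[\one_H\int_{t_1}^{t_2\wedge T_K}\!\!\!\int L(\dd r,\dd z)\int_{(r+\delta)\wedge t_2}^{t_2}\!\!\int g(y)\,p_{s-r}(z-y)^2\,\dd y\,\dd s\Big]-C,
\]
with $C$ independent of $\delta$. Since $p_t^2=p_{t/2}/(4\pi t)$, the inner double integral divided by $\log\frac1\delta$ tends to $g(z)/4\pi$. Fatou's lemma yields
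\[
\liminf_{\delta\to0}\frac{\Q[F\ell_\delta]}{\log(1/\delta)}\ge\frac\gamma{16}\,\Q[F;s\le T_K].
\]
The ratio $\ell_\delta/\log\frac1\delta$ is uniformly bounded, and it tends to zero on $\{s>T_K\}$. By the reverse Fatou lemma, $\Q[F(\bar\ell-\gamma/16);s\le T_K]\ge0$.

The function $\bar\ell$ is predictable. Since $H,t_1,t_2,g$ are arbitrary, the last inequality extends to indicators of all predictable sets. Hence $\bar\ell\ge\gamma/16$ a.e.\ on $\{s\le T_K\}$. Let $K\to\infty$.
\end{proof}

\subsection{Divergence of the pairing}

Fix $T>0$ and a non-zero $\psi\in C_c^+(\R^2)$. Let $(\tilde X,\tilde L)$ be a limit point from Theorem \ref{thm:main}(1), independent of $X$, with rate $\tilde\gamma$ and initial state $(\psi,\psi)$. Write $\tilde m=\tilde X^1+\tilde X^2$. On $\tilde\Omega\times[0,T]\times\R^2$, define
\[
\tilde\Q^1_\delta=P_\delta\tilde X^1_s(y)P_\delta\tilde X^2_s(y)\,\dd s\,\dd y\,\dd\tilde\PP,\qquad\tilde\Q^2_\delta=\tilde L(\dd s,\dd y)\,\dd\tilde\PP .
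\]
Both have mass at most $T\|\psi\|_2^2$. For $\lambda>0$ and $\mu\in M_F(\R^2)$, put
\[
\Theta^i_\delta(\mu)=\tilde\Q_\delta^i\Big[\exp\Big(-\frac\lambda2\int P_\delta\tilde m_s(y+x)\,\mu(\dd x)\Big)\Big].
\]

\begin{lemma}\label{lem:div}
Suppose that $\mu_\delta\to\mu$ weakly and $\limsup_{\e\to0}\e^{-2\alpha}\mu(B(0,\e))=\infty$. Then $\Theta_\delta^i(\mu_\delta)\to0$ for $i=1,2$.
\end{lemma}

\begin{proof}
We first show that
\[
\zeta(\e):=\max_i\sup_{\delta\le\e^2,\ |x|\le\e}\tilde\Q^i_\delta\big(P_\delta\tilde m_s(y+x)<\e^{-2\alpha}\big)\longrightarrow0\qquad(\e\to0).
\]
Apply Lemma \ref{lem:lower} to the lattice approximations of $\tilde X$, with lag $N\delta$. For $i=1$, take $t=t'=N(s+\delta)$. For $i=2$, take $t=Ns$ and $t'=t+N\delta$. Discard $\{s\le\e^\kappa\}$ and, by \eqref{eq:smallS}, $\{S_0<\e^\kappa\}$. On the remainder, $J\ge(2-\kappa)\log\frac1\e-C$. Since $\alpha<\tilde\gamma/16$, a small $\kappa$ gives the required bound uniformly for large $N$. The event is open, so the bound passes to the limit.

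Now let $\delta\le\e^2$. By Fubini's theorem and Markov's inequality, outside a set of $\tilde\Q^i_\delta$-measure $2\zeta(\e)$, we have $P_\delta\tilde m_s(y+x)\ge\e^{-2\alpha}$ on at least half of the $\mu_\delta$-mass of the open ball $B(0,\e)$. Therefore
\[
\limsup_{\delta\to0}\Theta^i_\delta(\mu_\delta)\le2\zeta(\e)+C\exp\big(-\tfrac\lambda4\e^{-2\alpha}\mu(B(0,\e))\big).
\]
Let $\e\to0$ along a sequence realizing the upper limit in the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
Let $\tilde X^\xi$ be the translate of $\tilde X$ by $\xi\in\R^2$, with collision local time $\tilde L^\xi$. Put
\[
E_{s,s'}=\exp\big(-\lambda w(X_s,P_\delta\tilde X^\xi_{s'})\big).
\]
Apply It\^o's formula in each time variable, as in Lemma \ref{lem:dual}, and integrate over the triangle $\mathcal T=\{s,s'\ge0,\ s+s'\le T\}$. The Laplacian terms cancel, and Fubini's theorem gives
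\begin{equation}\label{eq:contdual}
\int_0^T\E[E_{t,0}-E_{0,t}]\,\dd t=\lambda^2\big(\gamma I_1-\tilde\gamma I_2\big),
\end{equation}
where
\begin{align*}
I_1&=\E\int_{\mathcal T\times\R^2}E_{s,s'}\,P_\delta\tilde X^{\xi,1}_{s'}(y)P_\delta\tilde X^{\xi,2}_{s'}(y)\,L(\dd s,\dd y)\,\dd s',\\
I_2&=\E\int_{\mathcal T\times\R^2}E_{s,s'}\,P_\delta X^1_s(y)P_\delta X^2_s(y)\,\tilde L^\xi(\dd s',\dd y)\,\dd s .
\end{align*}
Take $\Q$ on the time interval $[0,T+1]$ and $\delta\le1$. Integrating over $\xi$, and using \eqref{eq:palm} for $I_2$, we get
\[
\int|I_1|\,\dd\xi\le\Q\big[\Theta^1_\delta(\overline X_s(y+\cdot))\big],\qquad
\int|I_2|\,\dd\xi\le\Q\big[\Theta^2_\delta(\overline X_{s-\delta}(y+\cdot));s>\delta\big].
\]
Both bounds tend to zero by Lemmas \ref{lem:high} and \ref{lem:div}, the continuity of $X$, and bounded convergence. Thus \eqref{eq:contdual} implies that, for a.e.\ $\xi$ and all rational $\lambda>0$,
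\[
\int_0^T\E\big[e^{-\lambda w(X_t,\tilde X_0^\xi)}\big]\dd t=\int_0^T\E\big[e^{-\lambda w(X_0,\tilde X_t^\xi)}\big]\dd t .
\]
Here $\tilde X_0^\xi$ and $X_0$ are identified with their densities.

The two pairings lie in $\Sigma$, are square integrable, and have the same mean $\bar w_t$. Expanding at $\lambda=0$ shows that the time integrals of $\E[w^2]$ agree. On the other hand, by (i) and \eqref{eq:mean}, these two expectations are $\bar w_t^2+2\gamma k_t$ and $\bar w_t^2+2\tilde\gamma k_t$, where
\[
k_t=\int_0^t\!\!\int P_s\phi_1(y)\,P_s\phi_2(y)\,P_{t-s}\psi(y-\xi)^2\,\dd y\,\dd s>0 .
\]
Hence $\gamma=\tilde\gamma$, a contradiction.
\end{proof}

\appendix

\section{Two first moment estimates}\label{app:first}

The first estimate compares averages of the initial state.

\begin{lemma}\label{lem:logsum}
For $1\le t\le t'\le2t$ and $x\in\Z^2$,
\[
\Q_t\Big[\log^+\frac{S_0}{Q_{t'}m_0(z+x)}\Big]\le C\fc\Big(1+\frac{|x|^2}t\Big).
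\]
\end{lemma}

\begin{proof}
The ratio is at most the larger of the corresponding ratios for $u$ and $v$. By Jensen's inequality and \eqref{eq:q},
\begin{align*}
\log^+\frac{U_0}{Q_{t'}u_0(z+x)}&\le\sum_d\frac{u_0(z+d)q_t(d)}{U_0}\log^+\frac{q_t(d)}{q_{t'}(d-x)}\\
&\le C\sum_d\frac{u_0(z+d)q_t(d)}{U_0}\Big(1+\frac{|d|^2+|x|^2}t\Big).
\end{align*}
Multiply by $U_0V_0$ and use $\sum_z\E[u_0(z+d)V_0]\le\fc$. The ratio for $v$ is treated in the same way.
\end{proof}

The second estimate bounds the profile around a collision until the barrier is crossed.

\begin{lemma}\label{lem:profile}
Let $t_1\le t\le t'$, $x\in\Z^2$ and $R_s=Q_{t'-s}m_s(z+x)$. For stopping times $\sigma=\sigma(z)\le\sigma_\Lambda\wedge t_1$,
\[
\Q_t\Big[\frac{R_\sigma}{S_0}\Big]\le\sum_\pm(q_{t+t'}*c_0)(\pm x)+\gamma\fc\,e^\Lambda\int_{t-t_1}^t\Big(\frac{1+t}{1+r}\Big)^bq_{2r+t'-t}(x)\,\dd r .
\]
\end{lemma}

\begin{proof}
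Write $R=R^1+R^2$ according to type. Then $U_0V_0R_0/S_0\le V_0R_0^1+U_0R_0^2$, which gives the first term. The drift of $UVR$ is
\[
\gamma S_s\sum_yq_{t-s}(z-y)\,q_{t'-s}(z+x-y)\,u_s(y)v_s(y)\,\dd s .
\]
Bound $S_s/S_0$ by the barrier, sum over $z$, and use $c_s(0)\le\fc$.
\end{proof}

\section{Proof of Proposition \ref{pro:key}}\label{app:key}

Fix $\bar\gamma<8$, $b\in(\bar\gamma/16,1/2)$ and a horizon $T_0$. Constants may depend on $\bar\gamma$ and $b$, but not on $T_0$. For $\gamma\le\bar\gamma$, define
\[
\fC(\gamma)=\sup\Lambda^{1/2}\,\Q_t(\sigma_\Lambda<t).
\]
The supremum is over $\Lambda\ge1$, $t\le T_0$, and all systems with $\fc\le1$ and rate at most $\gamma$. We will prove that
\begin{equation}\label{eq:gronwall}
\fC(\gamma)\le C+C\int_0^\gamma\fC(\gamma')\,\dd\gamma' .
\end{equation}

\subsection{The mean growth}

Lemma \ref{lem:conf}(3), applied conditionally on $\F_0$ and summed over $z$, gives
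\begin{equation}\label{eq:ent0}
\Q_t[Y_\delta]=\frac{\pi\gamma}4\int_\delta^tq_{2r}(0)\,c_{t-r}(0)\,\dd r+O(c_t(0)).
\end{equation}
Assume $\fc\le1$. By \eqref{eq:q}, $|c_{t-r}(0)-c_t(0)|\le Cr/t$ and $q_{2r}(0)=(4\pi r)^{-1}+O(r^{-2})$. Together with Lemma \ref{lem:conf}(1), this yields, for all rates up to $8$,
\begin{equation}\label{eq:ent}
\Q_t[Y_\delta]=aj\,c_t(0)+O(1),\qquad\Q_t[Y_\delta^-]\le2 .
\end{equation}
By Lemma \ref{lem:conf}(1) and Markov's inequality, $\Q_t(\sigma_\Lambda<t)\le C\log(2+T_0)/\Lambda$. Thus $\fC$ is finite. It is also non-decreasing.

\subsection{Varying the rate}

Fix an initial law with $\fc\le1$, times $\delta\le t\le T_0$, and $0<\eta\le\frac12$ with $\eta j\le1$. Define
\[
W(\gamma)=\sum_z\E_\gamma\big[S_0^\eta\,(S_{t-\delta}^{2-\eta}-S_0^{2-\eta})\big].
\]
Then $W(0)=0$, and Lemma \ref{lem:conf}(2) reads
\begin{equation}\label{eq:LapW}
\Q_t[e^{-\eta Y_\delta}]=c_t(0)-\kappa_\eta W(\gamma)+O(\eta).
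\end{equation}

\begin{lemma}\label{lem:deriv}
The function $W$ is non-decreasing on $[0,\infty)$. For $\gamma_1<\gamma_2\le\bar\gamma$,
\[
\frac{W(\gamma_2)-W(\gamma_1)}{\gamma_2-\gamma_1}\ge\frac j{2\pi}\,c_t(0)\,e^{-\eta j\gamma_2/16}-C-C\eta^{-1/2}\fC(\gamma_2).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: duality.} Let $(u,v)$ have rate $\gamma_2$. Let $(\tilde u,\tilde v)$ be an independent system with rate $\gamma_1$, started from $(q_\delta,q_\delta)$. Its correlation function is $\tilde c_r=q_{2(\delta+r)}$.

Apply Lemma \ref{lem:dual} conditionally on $\F_0$, up to time $t-\delta$, with $\psi=q_\delta(\cdot-z)$ and $f(w)=(w+\e)^{2-\eta}$. Let $\e\to0$, which is justified by $\la uv,\tilde u\tilde v\ra\le|w|^2$. On $\Sigma\setminus\{0\}$,
\[
\re\,(w^{2-\eta})''\ge(2-\eta)(1-\eta)\cos\tfrac{\pi\eta}4\,|w|^{-\eta}\ge0 .
\]
This proves monotonicity for all rates.

For $\tau\in[\delta,t]$, put $s=t-\tau$. Let $\Q_s$ be the collision measure of $(u,v)$, with marked site $y$. Let $\tilde\Q$ be that of $(\tilde u,\tilde v)$ at time $\tau-\delta$, with marked site $\tilde y$, divided by its mass $q_{2\tau}(0)$. Set
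\[
\nu_\tau=\Q_s\otimes\tilde\Q,\qquad z=y-\tilde y,\qquad\Pi=\sum_xm_s(y+x)\,\tilde m_{\tau-\delta}(\tilde y+x).
\]
The mass of $\nu_\tau$ is $c_s(0)\le1$. Summing the duality formula over $z$ and using $|w|\le\Pi$, we obtain
\begin{equation}\label{eq:Wdiff}
\frac{W(\gamma_2)-W(\gamma_1)}{\gamma_2-\gamma_1}\ge(2-C\eta)^+\int_\delta^tq_{2\tau}(0)\,\nu_\tau\big[(S_0/\Pi)^\eta\big]\dd\tau,
\end{equation}
where $S_0=Q_tm_0(z)$. We restrict the integral to $2\delta+4\le\tau\le t/2$.

\emph{Step 2: the large scales.} Let $\cS$ be the martingale $S$ of $(u,v)$ for the target $(s,y)$. Let $\tilde\cS$ be that of $(\tilde u,\tilde v)$ for the target $(\tau-\delta,\tilde y)$. Put $\rho=\tau/4$ and define
\[
\xi_1=\log\frac{\cS_{s-\rho}}{\cS_0},\quad
\xi_2=\log\frac{\tilde\cS_{\tau-\delta-\rho}}{\tilde\cS_0},\quad
\xi_3=\log\frac{\cS_0}{S_0},\quad
\xi_4=\log\frac\Pi{\tau\,\cS_{s-\rho}\,\tilde\cS_{\tau-\delta-\rho}} .
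\]
Since $\tau\tilde\cS_0=2\tau q_\tau(\tilde y)\le C$, we have
\[
\log(\Pi/S_0)\le\xi+\xi_4^+,\qquad\xi:=\xi_1^++\xi_2^++\xi_3^++C .
\]
By \eqref{eq:ent},
\[
\nu_\tau[\xi_1^+]\le c_s(0)\frac{\gamma_2}{16}\log\frac{1+t}{1+\tau}+C .
\]
By \eqref{eq:ent0}, Lemma \ref{lem:conf}(1) and \eqref{eq:q},
\[
\tilde\Q[\xi_2^+]\le\frac{\pi\gamma_1}4\int_\delta^{3\tau/4}\frac{q_{2(\tau-r)}(0)}{q_{2\tau}(0)}\,q_{2r}(0)\,\dd r+C\le\frac{\gamma_1}{16}\log\frac{1+\tau}{1+\delta}+C .
\]
The law of $\tilde y$ is $q_\tau(\cdot)^2/q_{2\tau}(0)\le Cq_\tau$, so Lemma \ref{lem:logsum} gives $\nu_\tau[\xi_3^+]\le C$. Altogether, $\nu_\tau[\xi]\le c_s(0)j\gamma_2/16+C$. Bounding the exponential below by its tangent at $\xi=j\gamma_2/16$, we get
\begin{equation}\label{eq:large}
\nu_\tau[e^{-\eta\xi}]\ge c_s(0)\,e^{-\eta j\gamma_2/16}-C\eta .
\end{equation}

\emph{Step 3: the small scales.} Restart each of the two systems $\rho$ time units before its target time. For the restarted systems, $\fc$ is at most $1$ and $Cq_{2\tau}(0)$, respectively. Let $A$ and $\tilde A$ be the events that they have $\sigma_\Lambda=\rho$. By the definition of $\fC$,
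\[
\nu_\tau\big((A\cap\tilde A)^c\big)\le C\fC(\gamma_2)\Lambda^{-1/2}.
\]
Put $k(x)=\int_0^\rho(\frac{1+\rho}{1+r})^bq_{2r}(x)\dd r$. Lemma \ref{lem:profile} gives
\[
\Q_s\Big[\frac{m_s(y+x)}{\cS_{s-\rho}};A\Big]\le2+Ce^\Lambda k(x),\qquad
\tilde\Q\Big[\frac{\tilde m_{\tau-\delta}(\tilde y+x)}{\tilde\cS_{\tau-\delta-\rho}};\tilde A\Big]\le\frac{2q_{2\tau}(x)}{q_{2\tau}(0)}+Ce^\Lambda k(x).
\]
We have $\|k\|_1\le C\rho$. Since $b<\frac12$, we also have
\[
\|k\|_2^2\le C\rho^{2b}\int_0^\rho\!\!\int_0^\rho\frac{\dd r\,\dd r'}{(rr')^b(r+r')}\le C\rho .
\]
This is the only place in this appendix where $\bar\gamma<8$ is needed. Multiplying the two profile bounds and summing over $x$ gives $\nu_\tau[e^{\xi_4};A\cap\tilde A]\le Ce^{2\Lambda}$. Hence, for $\Lambda\ge1$,
\[
\nu_\tau(\xi_4>3\Lambda)\le Ce^{-\Lambda}+C\fC(\gamma_2)\Lambda^{-1/2}.
\]
Integrating this tail bound, we find
\begin{equation}\label{eq:small}
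\nu_\tau[1\wedge\eta\xi_4^+]\le C\eta+C\eta^{1/2}\fC(\gamma_2).
\end{equation}

\emph{Step 4: conclusion.} As $\xi\ge0$, we have $(S_0/\Pi)^\eta\ge e^{-\eta\xi}-1\wedge\eta\xi_4^+$. Insert \eqref{eq:large} and \eqref{eq:small} into \eqref{eq:Wdiff}. On the retained range of $\tau$,
\[
\int q_{2\tau}(0)\,\dd\tau=\frac j{4\pi}+O(1),\qquad\int q_{2\tau}(0)\,|c_s(0)-c_t(0)|\,\dd\tau=O(1).
\]
These relations remain true if the range is empty, because $j$ is then bounded. The lemma follows from $\eta j\le1$.
\end{proof}

\subsection{Closing the estimate}

Sum Lemma \ref{lem:deriv} over a partition of $[0,\gamma]$ and let the mesh tend to zero. Since
\[
\frac{\pi\eta}8\int_0^\gamma\frac j{2\pi}\,e^{-\eta j\gamma'/16}\,\dd\gamma'=1-e^{-\eta aj},
\]
it follows from \eqref{eq:LapW} that
\begin{equation}\label{eq:Lap}
\Q_t[e^{-\eta Y_\delta}]\le c_t(0)\,e^{-\eta aj}+C\eta+C\eta^{1/2}\int_0^\gamma\fC .
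\end{equation}
Let $\varphi(x)=e^{-x}-1+x\ge0$. Combining \eqref{eq:Lap} with \eqref{eq:ent}, we obtain
\begin{equation}\label{eq:conc}
\Q_t\big[\varphi(\eta(Y_\delta-aj))\big]\le C\eta^{1/2}\Big(1+\int_0^\gamma\fC\Big).
\end{equation}

Choose $\beta>1$ with $b/\beta>\bar\gamma/16$. For $i\ge0$, put $J_i=\beta^i\Lambda$, and define $\delta_i\in[0,t]$ by
\[
\log\frac{1+t}{1+\delta_i}=J_i\wedge\log(1+t).
\]
Suppose the barrier is exceeded at time $s$, and let $i$ be minimal with $s\le t-\delta_i$. Then $\log(S_s/S_0)\ge bJ_i/\beta$. So, for $\Lambda$ larger than a constant, Lemma \ref{lem:conf}(1) and \eqref{eq:conc} with $\eta=1/J_i$ give
\[
\Q_t(\sigma_\Lambda<t)\le2\sum_{i\ge0}\Q_t\Big(Y_{\delta_i}\ge\frac{bJ_i}\beta-\log4\Big)\le C\Big(1+\int_0^\gamma\fC\Big)\sum_{i\ge0}J_i^{-1/2}.
\]
The last sum is $C\Lambda^{-1/2}$. For bounded $\Lambda$, the resulting estimate is trivial. This proves \eqref{eq:gronwall}. By Gronwall's inequality, $\fC(\bar\gamma)$ is bounded independently of $T_0$, which is part (1).

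For $\gamma<8$, part (2) follows from \eqref{eq:conc} with $\eta=1/J$. For $\gamma=8$, take $\gamma'<8$ and use $W(8)\ge W(\gamma')$ in \eqref{eq:LapW}. Together with \eqref{eq:Lap} at rate $\gamma'$ and \eqref{eq:ent} at rate $8$, this gives
\[
\Q_t\big[\varphi((Y_\delta-aj)/J)\big]\le C(8-\gamma')+C_{\gamma'}J^{-1/2},
\]
where the first constant is universal. Let $J\to\infty$ and then $\gamma'\uparrow8$. \qed

\section{Proof of Lemma \ref{lem:lower}}\label{app:lower}

We may assume $\fc\le1$. Fix $b\in(a,\frac12)$, and put $s_0=t-\rho$ and $\Lambda=\sqrt J$. For $s_0\le s\le t'-\delta$, let $R_s=Q_{t'-s}m_s(z+x)$. Outside a set of $\Q_t$-measure $o(1)$, the following three statements hold.
\begin{enumerate}[label=(\alph*)]
\item $S_{s_0}\ge e^{(a-\e/2)J}S_0$. This is Proposition \ref{pro:key}(2).
\item $R_{s_0}\ge e^{-\Lambda}S_{s_0}$. This follows from Lemma \ref{lem:logsum} for the system restarted at $s_0$.
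\item $R_s<e^{2\Lambda}S_{s_0}$ for all $s\in[s_0,t'-\delta]$.
\end{enumerate}
To see (c), note that the restarted system crosses its barrier with measure $O(\Lambda^{-1/2})$, by Proposition \ref{pro:key}(1). Stop it at the barrier, at time $t'-\delta$, or when $R$ reaches $e^{2\Lambda}S_{s_0}$, whichever comes first. In Lemma \ref{lem:profile}, we have $2r+t'-t\ge\delta$ throughout the integral, so the heat kernel there is at most $C/\rho$. The stopped value of $R/S_{s_0}$ therefore has integral at most $Ce^\Lambda$. Markov's inequality gives (c).

Now condition on $\F_{s_0}$ and assume that $e^{-\Lambda}\le R_{s_0}/S_{s_0}<e^{2\Lambda}$. Stop $R/S_{s_0}$ when it reaches an endpoint of $[e^{-\e J/2},e^{2\Lambda}]$, or at time $t'-\delta$. Let $p$ be the conditional probability, under the collision measure, of stopping at the lower endpoint. The Euclidean norm of the two type components of $R$ lies between $R/\sqrt2$ and $R$. So Lemma \ref{lem:conf}(4) gives
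\[
-\Lambda-\log\sqrt2\le-p\,\frac{\e J}2+2\Lambda ,
\]
and $p=O(J^{-1/2})$. Combined with (a)--(c), this shows that
\[
Q_\delta m_{t'-\delta}(z+x)=R_{t'-\delta}\ge e^{-\e J/2}S_{s_0}\ge e^{(a-\e)J}S_0
\]
outside a set of measure $o(1)$. \qed

\end{document}
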